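\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\cat}{\mathrm{cat}}
\newcommand{\peq}{\simeq_{(p)}}

\begin{document}

\title[Homotopy Types of Function Space Components]
{Homotopy Types of Function Space Components: Whitehead Products and Gauge Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Function space, Whitehead product, cyclic map, evaluation subgroup, gauge group, Samelson product}
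\subjclass[2020]{55P15, 55Q15, 54C35, 55R35}

\begin{abstract}
We consider G.~W.~Whitehead's problem of sorting the components of a function space by homotopy type. Let $X$ be a finite double suspension, $Y$ a finite simply connected complex, and $N$ the order of $f\in[X,Y]$ modulo the cyclic maps. We prove that the components of $kf$ and $lf$ are homotopy equivalent at every prime if and only if $(k,N)=(l,N)$. It follows that a component is equivalent to the null component exactly when its maps are cyclic, and that the components have finitely many homotopy types exactly when the cyclic maps have finite index. The same method classifies, prime by prime, the gauge groups over any closed oriented $4$-manifold with any simply connected simple structure group, in terms of the order of one Samelson product. It also shows that the classifying spaces of the gauge groups over $S^4$ with instanton numbers $k$ and $l$ are equivalent only when $k=\pm l$.
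\end{abstract}

\maketitle

\section{Introduction}
Let $X$ and $Y$ be based CW complexes, with $X$ finite and $Y$ simply connected of finite type. For $f\in[X,Y]$, write $\map(X,Y;f)$ for the component of $f$ in the space of free maps. G.~W.~Whitehead \cite{Wh} found that different components need not be homotopy equivalent, and he traced the difference to the Whitehead product. We determine which components are equivalent, one prime at a time, among the multiples of any given map from a double suspension. We do the same for gauge groups and for their classifying spaces.

We proceed as follows. In Section~\ref{sec:fibrewise} we regard the components as the pieces $E_k$ of a fibrewise group, and we record the evident equivalences among them. The next two sections, which are carried out for an abstract fibrewise group, show that there are no other local equivalences. In Section~\ref{sec:count} we count the homotopy classes of maps into $E_k$ from a finite complex whose reduced homology is a $p$-group. The count is a non-decreasing function of the $p$-adic valuation $\nu_p(k)$. In Section~\ref{sec:test} we construct complexes for which it jumps at any prescribed place.

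Our main result is in Section~\ref{sec:main}. Recall that $f$ is \emph{cyclic} if $(f\mid 1)\colon X\vee Y\to Y$ extends over $X\times Y$. For a double suspension $X$ the cyclic maps form a subgroup $G(X,Y)$ of $[X,Y]$, which for a sphere is the Gottlieb group. Suppose that $Y$ is finite, and let $N$ be the order of $f$ in $[X,Y]/G(X,Y)$, with $N=0$ if this order is infinite. We prove that
$$\map(X,Y;kf)\peq\map(X,Y;lf)$$
if and only if
\begin{equation}\label{eq:gcd}
\min\{\nu_p(k),\nu_p(N)\}=\min\{\nu_p(l),\nu_p(N)\}
\end{equation}
(Theorem~\ref{thm:main}). Two consequences concern all the components at once. First,
$$\map(X,Y;f)\simeq\map(X,Y;0)\iff f\text{ is cyclic}$$
(Corollary~\ref{cor:null}). Second, the components have finitely many homotopy types if and only if $G(X,Y)$ has finite index (Corollary~\ref{cor:finite}).

Section~\ref{sec:gauge} treats gauge groups. Let $G$ be a compact, simply connected, simple Lie group, and let $\cG_k$ be the gauge group of the principal $G$-bundle of instanton number $k$ over a closed, connected, oriented $4$-manifold. We show that $\cG_k\peq\cG_l$ if and only if (\ref{eq:gcd}) holds, where $N$ is now the order of a Samelson product (Theorem~\ref{thm:gauge}). Over $S^4$ we obtain
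$$B\cG_k\simeq B\cG_l\iff k=\pm l$$
for every such $G$ (Theorem~\ref{thm:BG}). Both theorems are proved for more general base spaces.

We use the standard theory of localization and completion of nilpotent spaces \cite{BK,HMR}. The symbol $\peq$ means homotopy equivalence after localization at the prime $p$. We put $\nu_p(0)=\infty$, so that (\ref{eq:gcd}) holds for all $p$ exactly when the greatest common divisors $(k,N)$ and $(l,N)$ agree. All spaces have the homotopy type of CW complexes, and $[-,-]$ denotes based homotopy classes.

\begin{remark}
The classification of components has a long history, surveyed in \cite{Sm}. Hansen \cite{Han} settled the case of $\map(S^n,S^n)$ by computing homotopy groups. Lupton and Smith \cite{LS1} showed that components which differ by a cyclic map are equivalent, and this gives the easy halves of Corollaries~\ref{cor:null} and~\ref{cor:finite}. In \cite{LS2} they computed the rational Whitehead products of a general component and showed that these depend on $f$. Rational invariants cannot separate $kf$ from $lf$ when $kl\neq0$.

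For gauge groups, Crabb and Sutherland \cite{CS} proved that there are only finitely many homotopy types. Over a sphere, the sufficiency of (\ref{eq:gcd}) is a lemma of Theriault \cite{Th}. Its necessity has been established for particular groups, beginning with $SU(2)$ \cite{Ko}, $SU(3)$ \cite{HK} and $Sp(2)$ \cite{Th}, and at particular primes, such as the regular ones \cite{KKT}. In other cases the known necessary and sufficient conditions involve different integers; see \cite{KTT} and, for non-spin $4$-manifolds, \cite{So}. For classifying spaces, Tsukuda \cite{Ts} proved Theorem~\ref{thm:BG} for $SU(2)$-bundles over $S^4$, and Kishimoto and Tsutaya \cite{KT} showed that infinitely many homotopy types occur for general $G$.

What is new here is the necessity of (\ref{eq:gcd}), by an argument that involves no computation with $Y$ or $G$. The idea of comparing the sizes of the sets $[T,\cG_k]$ for a well-chosen complex $T$ comes from \cite{Ko,HK}. We let $T$ vary over all finite torsion complexes, in the spirit of Lov\'asz's counting of homomorphisms \cite{Lo}. We do not compute the integers $N$. Nor do we decide in general whether spaces that are equivalent at every prime are integrally equivalent.
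\end{remark}

\section{The Fibrewise Group of a Function Space}\label{sec:fibrewise}
Let $\omega\colon\map(X,Y)\to Y$ be evaluation at the basepoint. A based map $\varphi\colon T\to Y$ lifts through $\omega$ to $\map(X,Y;f)$ if and only if $(f\mid\varphi)\colon X\vee T\to Y$ extends over $X\times T$. When $X$ and $T$ are suspensions, this says that the generalized Whitehead product $[f,\varphi]$ vanishes. When $X$ is a suspension, the fibres of $\omega$ are loop spaces and lifts can be multiplied. We isolate this structure.

By a \emph{graded fibrewise group} over a based space $B$ we mean a sequence of Hurewicz fibrations $E_k\to B$, $k\in\Z$, with path connected fibres, together with an associative multiplication
$$E_k\times_BE_l\longrightarrow E_{k+l}$$
over $B$, for which a section of $E_0$ is a unit. We write $\cH=\coprod_kE_k$. Each fibre of $\cH$ is a monoid with $\pi_0=\Z$, so translation by any of its points is a homotopy equivalence. Let $F_k$ be the fibre of $E_k$ over the basepoint, and put $\pi_n=\pi_n(F_0)$ for $n\geq1$. We call $\cH$ \emph{admissible} if
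\begin{itemize}
\item[(a)] $B$ is a simply connected CW complex of finite type;
\item[(b)] the groups $\pi_n$ are finitely generated, and the spaces $E_k$ are nilpotent;
\item[(c)] left and right translation by a point of $F_1$ induce the same isomorphism $\pi_n(F_0)\to\pi_n(F_1)$ for every $n\geq1$.
\end{itemize}
Condition (c) identifies every $\pi_n(F_k)$ with $\pi_n$, in such a way that the multiplication $F_k\times F_l\to F_{k+l}$ induces addition.

\begin{example}\label{ex:map}
Let $X=\Sigma^2X'$ with $X'$ finite, let $Y$ be simply connected of finite type, and let $f\in[X,Y]$. The fibre of $\omega$ over $y$ is the loop space of $\map_*(\Sigma X',(Y,y))$ at the constant map. Using Moore loops, we make the multiplication associative and unital. Let $E_k$ be a copy of the component of $kf$, so that $E_k\simeq\map(X,Y;kf)$. These spaces are nilpotent \cite[II.2.5]{HMR}, and (c) holds because the fibre of $\omega$ is a double loop space. So $\cH$ is admissible.
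\end{example}

From now on $\cH$ is admissible and $p$ is a fixed prime. Let $\varphi\colon T\to B$ be a map from a connected complex. The lifts of $\varphi$ to $\cH$ form a monoid whose path components form a group $\Gamma(\varphi)$. The grading gives a homomorphism $\deg\colon\Gamma(\varphi)\to\Z$. We define the \emph{order} $e(\varphi)\geq0$ by $\deg\Gamma(\varphi)=e(\varphi)\Z$. Thus
\begin{equation}\label{eq:order}
\varphi\text{ lifts to }E_k\iff e(\varphi)\text{ divides }k.
\end{equation}
Since $F_k$ is connected, a lift of a based map can be deformed to take any prescribed value in $F_k$ at the basepoint. Put
$$\nu(\varphi)=\nu_p(e(\varphi)),\qquad n_p(\cH)=\sup\{\nu(\varphi)\mid T\text{ finite}\}.$$
We write $\nu(T)$ for $\nu(\varphi)$ when the map is understood. Clearly $\nu(\varphi\circ j)\leq\nu(\varphi)$. So if $B$ is finite, then $n_p(\cH)=\nu(1_B)$. In Example~\ref{ex:map}, $e(1_Y)$ is the order of $f$ modulo $G(X,Y)$.

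The following is the easy direction of all our theorems (compare \cite{LS1,Th}).

\begin{proposition}\label{prop:easy}
For every $k$ we have $E_k\simeq E_{-k}$. Suppose that $E_N\to B$ has a section, as it always does for $N=0$. If $k$ and $l$ satisfy {\em(\ref{eq:gcd})}, then $E_k\peq E_l$. If moreover the groups $\pi_n$ are all finite and $(k,N)=(l,N)$, then $E_k\simeq E_l$.
\end{proposition}

\begin{proof}
A fibrewise homotopy inverse gives $E_k\simeq E_{-k}$, so we may assume $k,l\geq0$. Multiplication by a section of $E_N$ is a fibre homotopy equivalence $E_k\to E_{k+N}$. For $u>0$, the $u$th power map $E_k\to E_{uk}$ induces multiplication by $u$ on the groups $\pi_n$, by (c). If $u$ is prime to $p$, it is therefore a $p$-local equivalence on fibres and on total spaces.

Assume (\ref{eq:gcd}). If $\nu_p(k)=\nu_p(l)$, then $uk=vl$ for some positive $u,v$ prime to $p$. Otherwise both valuations are at least $\nu_p(N)$, and $N$ divides both $uk$ and $ul$ for some positive $u$ prime to $p$. In either case $E_k$ and $E_l$ are joined by a chain of the maps above.

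All these maps are maps over $B$, so the fibrewise $p$-localizations of $E_k$ and $E_l$ are equivalent over $B$. When the groups $\pi_n$ are finite, $E_k$ is the fibrewise product of its fibrewise localizations at all primes. This gives the last assertion.
\end{proof}

\section{Counting Maps into a Fibrewise Group}\label{sec:count}
By a \emph{test complex} we mean a finite, connected, based CW complex $T$ with $\widetilde H_*(T;\Z[1/p])=0$. For such a complex, $\widetilde H^*(T;\pi)$ is a finite $p$-group for every finitely generated abelian group $\pi$.

We begin with the obstruction theory for lifts. Let $\cH[n]$ be the fibrewise $n$th Postnikov section of $\cH$. For $\varphi\colon T\to B$, let $\Gamma^n_j(\varphi)$ be the $j$th homotopy group of the space of lifts of $\varphi$ to $\cH[n]$, based at the unit. As $\cH[0]\simeq B\times\Z$, we have $\Gamma^0_0=\Z$ and $\Gamma^0_j=0$ for $j>0$.

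\begin{lemma}\label{lem:exact}
Let $T$ be finite and connected. The groups $\Gamma^n_j=\Gamma^n_j(\varphi)$ are finitely generated and nilpotent. For $n\geq1$ and $j\geq0$ there are exact sequences of groups, natural in $T$,
\begin{equation}\label{eq:exact}
\Gamma^{n-1}_{j+1}\to H^{n-j}(T;\pi_n)\to\Gamma^n_j\to\Gamma^{n-1}_j\to H^{n-j+1}(T;\pi_n).
\end{equation}
The image of $\Gamma^n_0\to\Z$ contains $e(\varphi)\Z$, and equals it when $n\geq\dim T$. If $T$ is a test complex, then $e(\varphi)$ is a power of $p$.
\end{lemma}

\begin{proof}
The fibrewise classifying space of $\cH$ is a fibration over $B$ with a section. Its fibre is a simple space by (c), and $B$ is simply connected. So its fibrewise Postnikov tower consists of principal fibrations with untwisted coefficients, and the $k$-invariants vanish on the section. Passing to spaces of lifts of $\varphi$ gives fibration sequences with base $\map(T,K(\pi_n,n+2))$. Their exact homotopy sequences are (\ref{eq:exact}). The image of $H^n(T;\pi_n)$ in $\Gamma^n_0$ is central, being the image of a connecting map from a second homotopy group to a fundamental group. By induction, all the groups are finitely generated and nilpotent.

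If $n\geq\dim T$, there is no obstruction to lifting from $\cH[n]$ to $\cH$. If $T$ is a test complex, the image of $\Gamma^n_0$ in $\Gamma^{n-1}_0$ is the kernel of a homomorphism to the finite $p$-group $H^{n+1}(T;\pi_n)$. The remaining assertions follow.
\end{proof}

Choose $a\in F_1$. For $k\geq0$, take $a^k$ as the basepoint of $E_k$. For a test complex $T$, put
$$c_T(k)=\#\,[T,E_k].$$
This number depends only on the $p$-local homotopy type of $E_k$. Indeed, the map $\widetilde H^*(T;\pi)\to\widetilde H^*(T;\pi_{(p)})$ is an isomorphism for every abelian group $\pi$. Induction on a principal refinement of the Postnikov tower then shows that $[T,E_k]\to[T,(E_k)_{(p)}]$ is a bijection.

The main result of this section is the following formula.

\begin{theorem}\label{thm:count}
Let $T$ be a test complex. There are rational numbers $w_j\geq0$, almost all zero, such that
$$c_T(k)=\sum_{0\leq j\leq\nu_p(k)}w_j\qquad\text{for all }k\geq0.$$
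Furthermore, $w_{\nu(\varphi)}>0$ for every map $\varphi\colon T\to B$.
\end{theorem}

\begin{proof}
Consider the fibration $\map_*(T,E_k)\to\map_*(T,B)$. Its fibre over $\varphi$ is the space $L_k(\varphi)$ of based lifts of $\varphi$. Put
$$\Pi_\varphi=\pi_1(\map_*(T,B),\varphi),\qquad M_\varphi=\pi_0L_0(\varphi).$$
The set $[T,B]$ and the groups $\Pi_\varphi$ and $M_\varphi$ are finite, by obstruction theory. The set $[T,E_k]$ is the disjoint union, over $[\varphi]\in[T,B]$, of the orbit sets of $\Pi_\varphi$ on $\pi_0L_k(\varphi)$.

If $s\in L_k(\varphi)$, then multiplication by $s$ is a homotopy equivalence from $L_0(\varphi)$ to $L_k(\varphi)$. So $\pi_0L_k(\varphi)$ is either empty or a free and transitive $M_\varphi$-set. The multiplication is defined fibrewise over $\map_*(T,B)$. Hence $\Pi_\varphi$ acts on $M_\varphi$ by automorphisms, and
$$\gamma(m\cdot s)=\gamma(m)\cdot\gamma(s)$$
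for $\gamma\in\Pi_\varphi$, $m\in M_\varphi$ and $s\in\pi_0L_k(\varphi)$. It follows that the number of points of $\pi_0L_k(\varphi)$ fixed by $\gamma$ is either zero or $\#M_\varphi^\gamma$, where $M^\gamma_\varphi$ is the subgroup fixed by $\gamma$. The latter number does not depend on $k$.

Now $\gamma$ has a fixed point if and only if it lifts to a closed loop in $\map_*(T,E_k)$. This happens if and only if its adjoint
$$\Phi_\gamma\colon T\wedge S^1_+\longrightarrow B$$
lifts to $E_k$. The space $T\wedge S^1_+$ is again a test complex, so $e(\Phi_\gamma)$ is a power of $p$ by Lemma~\ref{lem:exact}. By (\ref{eq:order}), $\gamma$ has a fixed point exactly when $\nu(\Phi_\gamma)\leq\nu_p(k)$.

The number of orbits of a finite group is the average number of fixed points of its elements. So the formula holds with
$$w_j=\sum_{[\varphi]\in[T,B]}\ \frac1{\#\Pi_\varphi}\sum_{\substack{\gamma\in\Pi_\varphi\\ \nu(\Phi_\gamma)=j}}\#M_\varphi^\gamma .$$
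For $\gamma=1$, each of the maps $\varphi$ and $\Phi_\gamma$ factors through the other, and so $\nu(\Phi_\gamma)=\nu(\varphi)$. This term makes $w_{\nu(\varphi)}$ positive.
\end{proof}

\section{Test Complexes of Prescribed Order}\label{sec:test}
To use Theorem~\ref{thm:count}, we need maps from test complexes that realize every value of $\nu$ up to $n_p(\cH)$. We first produce a large supply of test complexes.

\begin{lemma}\label{lem:telescope}
Let $D$ be a connected space whose homotopy groups, including $\pi_1(D)$, are countable abelian $p$-torsion groups. Then $D$ is homotopy equivalent to the mapping telescope of a sequence $T_1\to T_2\to\cdots$ of test complexes.
\end{lemma}

\begin{proof}
We may take $D$ to be an increasing union of a sequence of finite connected complexes. It suffices to show that any map $C\to D$ from a finite connected complex extends over a test complex containing $C$. For then we can interleave these subcomplexes of $D$ with test complexes.

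The image of $\pi_1(C)$ in $\pi_1(D)$ is a finite $p$-group. After attaching finitely many $2$-cells to $C$, we may assume that $\pi_1(C)$ is itself a finite $p$-group. The higher homotopy groups of $C$ are then finitely generated. Let $n=\max\{2,\dim C\}$. For $i=2,\dots,n-1$ in turn, attach finitely many $(i+1)$-cells to kill the kernel of $\pi_i(C)\to\pi_i(D)$. Now $\dim C\leq n$, and $\pi_i(C)$ is a finite $p$-group for $i<n$.

Apply the Hurewicz theorem modulo $p$-groups to the universal cover of $C$, and use the transfer. We find that $\widetilde H_i(C;\Z[1/p])=0$ for $i<n$, and that
$$\pi_n(C)\otimes\Z[1/p]\longrightarrow H_n(C;\Z[1/p])$$
is onto. The target is a free $\Z[1/p]$-module, and $\pi_n(D)$ is $p$-torsion. So we can choose elements in the kernel of $\pi_n(C)\to\pi_n(D)$ that map to a basis of the target. Attaching $(n+1)$-cells along these elements gives the required test complex.
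\end{proof}

Next we show that test complexes detect the $p$-part of the order.

\begin{proposition}\label{prop:detect}
Let $C$ be a finite simply connected complex and $\varphi\colon C\to B$ a map. Then $\nu(\varphi)$ is the supremum of the numbers $\nu(\varphi\circ j)$, taken over all maps $j\colon T\to C$ from test complexes.
\end{proposition}

\begin{proof}
Let $D$ be the homotopy fibre of the localization $C\to C[1/p]$. It satisfies the hypotheses of Lemma~\ref{lem:telescope}, so we may write it as a telescope of test complexes $T_r$. Let $\varphi_r\colon T_r\to B$ be the resulting maps. The fibre $\Omega C[1/p]$ of $D\to C$ is acyclic mod $p$. So for every finite abelian $p$-group $\pi$ we have
$$H^*(C;\pi)\cong H^*(D;\pi)\cong\varprojlim_rH^*(T_r;\pi).$$
Denote pro-$p$ completion by a hat. For a finite complex $W$ and a finitely generated abelian group $\pi$, we have $H^*(W;\pi)^\wedge=\varprojlim_sH^*(W;\pi/p^s\pi)$. Interchanging limits gives
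$$H^*(C;\pi_n)^\wedge\cong\varprojlim_rH^*(T_r;\pi_n)^\wedge .$$
Pro-$p$ completion is exact on finitely generated nilpotent groups \cite[Ch.~VI]{BK}, and inverse limits are exact on compact groups. So (\ref{eq:exact}), the five lemma and induction on $n$ give isomorphisms
$$\Gamma^n_j(\varphi)^\wedge\cong\varprojlim_r\Gamma^n_j(\varphi_r)^\wedge$$
for all $n$ and $j$.

Take $j=0$ and $n\geq\dim C$, and consider the images of the two sides under the degree map to the $p$-adic integers $\Z_p$. The left side has image $e(\varphi)\Z_p$. By compactness, the image of the right side is the intersection of the images of the groups $\Gamma^n_0(\varphi_r)^\wedge$. This intersection contains $\bigcap_re(\varphi_r)\Z_p$. Hence $\nu(\varphi)\leq\sup_r\nu(\varphi_r)$. The opposite inequality is clear.
\end{proof}

The order can grow by a large power of $p$ when a single cell is attached. We obtain the intermediate values by altering that cell.

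\begin{proposition}\label{prop:interpolate}
Suppose that $0\leq i<n_p(\cH)$. Then there are a test complex $T$ and a map $\varphi\colon T\to B$ with $\nu(\varphi)=i+1$.
\end{proposition}

\begin{proof}
Give $B$ a cell structure with one vertex, no $1$-cells and finite skeleta. A point has $\nu=0$, and some skeleton has $\nu>i$. Adding the cells one at a time, in order of dimension, we find finite subcomplexes $C=C'\cup e^d$ with
$$\nu(C')\leq i<\nu(C).$$
The value of $\nu$ on a wedge is the maximum of its values on the summands. So if $d=2$ we may take $C'$ to be a point.

Put $A=\pi_{d-1}$, and let $\xi\in\pi_d(B,C')$ be the class of the cell. A lift $s\colon C'\to E_k$ of the inclusion carries $\xi$ to an element $o(s)$ of the $d$th relative homotopy group of $E_k\to B$. This group is $\pi_{d-1}(F_k)=A$. The lift extends over $C$ if and only if $o(s)=0$. The construction is additive in $\xi$, and by (c) it is also additive in $s$. So we have a homomorphism
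$$(\deg,o)\colon\Gamma(C')\longrightarrow\Z\oplus A.$$
Let $S\subseteq\Z_{(p)}\oplus A_{(p)}$ be the localization of its image, and put $J=\{x\mid(0,x)\in S\}$. Since $\nu(C')\leq i$, there is an element $x_0$ with $(p^i,x_0)\in S$.

For a subgroup $Q$ of $A$, let $\nu_Q$ be the valuation of a generator of the group $\{\deg s\mid o(s)\in Q\}$. For $j\geq i$ we have
\begin{equation}\label{eq:nuQ}
\nu_Q\leq j\iff p^{\,j-i}x_0\in J+Q_{(p)} .
\end{equation}
For $Q=0$ we have $\nu_Q=\nu(C)>i$, and hence $x_0\notin J$. As $A$ is finitely generated, there is an $r\geq1$ with $x_0\notin J+p^rA_{(p)}$. Define
$$Q_t=\{x\in A\mid p^tx\in p^rA\}\qquad(0\leq t\leq r).$$
Then $Q_0=p^rA$, $Q_r=A$ and $pQ_{t+1}\subseteq Q_t$. Let $t$ be the largest index with $x_0\notin J+(Q_t)_{(p)}$. Then $t<r$ and $x_0\in J+(Q_{t+1})_{(p)}$, so that $px_0\in J+(Q_t)_{(p)}$. By (\ref{eq:nuQ}), $\nu_{Q_t}=i+1$.

We now realize this number by a complex. Map $C'\vee S^{d-1}$ to $B$ by collapsing the sphere. In the $d$th relative homotopy group of this map, let $\iota$ be the class given by the sphere and its constant null-homotopy. Use the class $p^t\xi+p^r\iota$ to attach a cell and extend the map, obtaining
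$$W=(C'\vee S^{d-1})\cup e^d\longrightarrow B.$$
A lift over $C'\vee S^{d-1}$ consists of a lift $s$ over $C'$ together with an arbitrary element $y\in A$. The obstruction to extending it over $W$ is $p^to(s)+p^ry$. So $s$ extends over $W$ if and only if $o(s)\in Q_t$. Therefore $\nu(W)=i+1$.

If $d=2$, then $W=S^1\cup_{p^r}e^2$ is already a test complex. If $d\geq3$, then $W$ is simply connected, and Proposition~\ref{prop:detect} gives a map $T\to W$ from a test complex with $\nu(T)=i+1$.
\end{proof}

Together these results give the converse of Proposition~\ref{prop:easy}.

\begin{theorem}\label{thm:abstract}
Let $\cH$ be admissible, and put $n=n_p(\cH)$. If
$$\min\{\nu_p(k),n\}<\min\{\nu_p(l),n\},$$
then $(E_l)_{(p)}$ is not a homotopy retract of $(E_k)_{(p)}$. In particular, these two spaces are not homotopy equivalent.
\end{theorem}

\begin{proof}
We may assume $k,l\geq0$. Put $i=\nu_p(k)$, so that $i<n$ and $i<\nu_p(l)$. Choose $T$ and $\varphi$ as in Proposition~\ref{prop:interpolate}. By Theorem~\ref{thm:count},
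$$c_T(l)-c_T(k)\geq w_{i+1}>0.$$
A homotopy retraction would give an injection of $[T,(E_l)_{(p)}]$ into $[T,(E_k)_{(p)}]$, which is impossible.
\end{proof}

\section{Classification of Function Space Components}\label{sec:main}
We now return to function spaces. Throughout this section, $X$ is the double suspension of a finite complex and $Y$ is a finite simply connected complex. The group $[X,Y]$ is then finitely generated and abelian.

\begin{theorem}\label{thm:main}
Let $f\in[X,Y]$, and let $N$ be the order of $f$ in $[X,Y]/G(X,Y)$, with $N=0$ if the order is infinite. For all integers $k,l$ and every prime $p$,
$$\map(X,Y;kf)\peq\map(X,Y;lf)$$
if and only if $\min\{\nu_p(k),\nu_p(N)\}=\min\{\nu_p(l),\nu_p(N)\}$.

In particular, an integral homotopy equivalence between these components implies $(k,N)=(l,N)$. The converse holds if $N=0$, and also if the groups $\pi_n(\map_*(X,Y;0))$ are finite for all $n\geq1$.
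\end{theorem}

\begin{proof}
Let $\cH$ be the fibrewise group of Example~\ref{ex:map}. Then $e(1_Y)=N$, so $E_N$ has a section and $n_p(\cH)=\nu_p(N)$. Apply Proposition~\ref{prop:easy} and Theorem~\ref{thm:abstract}. When $N=0$, the condition $(k,N)=(l,N)$ says that $k=\pm l$.
\end{proof}

\begin{corollary}\label{cor:null}
The component $\map(X,Y;f)$ is homotopy equivalent to the null component if and only if $f$ is cyclic.
\end{corollary}

\begin{proof}
If the components are equivalent, take $k=1$ and $l=0$ in Theorem~\ref{thm:main} to get $N=1$. If $f$ is cyclic, multiplication by a section of $E_1$ is an equivalence $E_0\to E_1$.
\end{proof}

Thus an arbitrary homotopy equivalence with the null component, not assumed to respect $\omega$, forces the evaluation fibration to have a section.

\begin{corollary}\label{cor:finite}
The components of $\map(X,Y)$ have finitely many homotopy types if and only if $G(X,Y)$ has finite index in $[X,Y]$. If the index is infinite, then they have infinitely many $p$-local homotopy types for every prime $p$.
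\end{corollary}

\begin{proof}
Components in the same coset of $G(X,Y)$ are equivalent, by multiplication with a section of $\omega$. If the index is infinite, some $f$ has $N=0$. By Theorem~\ref{thm:main}, the components of $f,pf,p^2f,\dots$ then have distinct $p$-local homotopy types.
\end{proof}

For maps out of spheres, the integer $N$ is usually known without computation.

\begin{corollary}\label{cor:sphere}
The following holds for every even $m\geq2$, and for all but at most $\cat(Y)$ odd values of $m\geq3$. If $\alpha\in\pi_m(Y)$ has infinite order, then
$$\map(S^m,Y;k\alpha)\simeq\map(S^m,Y;l\alpha)\iff k=\pm l.$$
\end{corollary}

\begin{proof}
By a theorem of F\'elix and Halperin, the Gottlieb groups of $Y_\Q$ vanish in even degrees and have total dimension at most $\cat(Y)$ \cite[Prop.~29.8]{FHT}. In each degree in which they vanish, $G(S^m,Y)$ is finite, and so $N=0$.
\end{proof}

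The restriction to the multiples of one map cannot simply be dropped from Theorem~\ref{thm:main}.

\begin{example}
Let $X=S^2$ and $Y=S^2\times S^2$, so that $[X,Y]=\Z\oplus\Z$ and $G(X,Y)=0$. The components of $(1,0)$ and $(0,1)$ are homeomorphic, although these classes generate different subgroups. On the other hand, $\pi_1(\map(S^2,S^2;k))$ has order $2|k|$ for $k\neq0$ \cite{Han}. So the components of $(1,2)$ and $(1,3)$ are inequivalent, although both classes are indivisible and of infinite order.
\end{example}

\section{Homotopy Types of Gauge Groups}\label{sec:gauge}
Let $G$ be a compact, simply connected Lie group. Let $M=M'\cup_\psi e^m$ be a finite connected complex, where $m\geq2$ and the attaching map $\psi$ is based. Fix a based map $\alpha\colon S^{m-1}\to G$. Let $P_k$ be the principal $G$-bundle obtained by gluing the trivial bundles over $M'$ and $e^m$ with the pointwise power $\alpha^k$, and let $\cG_k$ be its gauge group.

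The case of most interest is that of a closed, connected, oriented $4$-manifold $M$ and a simple group $G$. If $\alpha$ generates $\pi_3(G)$, then the $P_k$ are all the principal $G$-bundles over $M$, and $k$ is the instanton number.

Let $N$ be the order of the Samelson product $\langle\alpha,1_G\rangle$ in the cokernel of
$$\psi^*\colon[M'\wedge G,G]\longrightarrow[S^{m-1}\wedge G,G].$$
The group on the right is finitely generated and abelian, and $G$ is rationally homotopy commutative. So $N$ is finite. For $M=S^m$, it is simply the order of $\langle\alpha,1_G\rangle$.

We will see that the set of components of $\cG_k$ does not depend on $k$. By the localization of $\cG_k$ we mean that of its identity component.

\begin{theorem}\label{thm:gauge}
For all integers $k,l$ and every prime $p$, we have $\cG_k\peq\cG_l$ if and only if
$$\min\{\nu_p(k),\nu_p(N)\}=\min\{\nu_p(l),\nu_p(N)\}.$$
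Hence $\cG_k$ and $\cG_l$ are equivalent at every prime if and only if $(k,N)=(l,N)$, and the number of classes under this relation is the number of positive divisors of $N$.
\end{theorem}

\begin{proof}
We exhibit the gauge groups as the pieces of a fibrewise group over $G$. Define
$$\partial\colon G\to\Omega^{m-1}G,\qquad\partial(g)=\alpha g\alpha^{-1}g^{-1}.$$
This is the adjoint of $\langle\alpha,1_G\rangle$ (compare \cite{La}).

A gauge transformation of $P_k$ is a pair of maps $u\colon M'\to G$ and $v\colon D^m\to G$ with $u\circ\psi=\alpha^kv\alpha^{-k}$ on $S^{m-1}$. The two maps take the same value $g$ at the basepoint. Write $u=hg$ and $v=wg$, with $h$ and $w$ based. The condition becomes
$$w|_{S^{m-1}}=\alpha^{-k}\,(h\circ\psi)\,g\,\alpha^kg^{-1}.$$
The restriction $\map_*(D^m,G)\to\Omega^{m-1}G$ is a fibration with contractible total space. So $\cG_k$ is the homotopy fibre of the map $G\times\map_*(M',G)\to\Omega^{m-1}G$ given by the right-hand side. The group $\Omega^{m-1}G$ is homotopy commutative, and the Samelson product is additive in $\alpha$. Hence this map is homotopic to $(g,h)\mapsto(h\circ\psi)\,\partial(g)^{-k}$. Therefore $\cG_k$ is homotopy equivalent to
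$$\widetilde E_k=\{(g,h,\lambda)\mid\lambda\text{ is a path in }\Omega^{m-1}G\text{ from }h\circ\psi\text{ to }\partial(g)^k\}.$$

Projection to $g$ is a fibration $\widetilde E_k\to G$. Pointwise multiplication of the coordinates $h$ and $\lambda$ defines an associative product $\widetilde E_k\times_G\widetilde E_l\to\widetilde E_{k+l}$. Since $\partial(1)$ is constant, the fibre of $\coprod_k\widetilde E_k$ over $1$ is the direct product of groups $\Z\times\Lambda$. Here $\Lambda\simeq\map_*(M,G)$ is the homotopy fibre of $h\mapsto h\circ\psi$. As $G$ is simply connected, $\pi_0(\cG_k)$ is in bijection with $\pi_0(\Lambda)$.

Let $a$ be the central element $(1,1)$ of $\Z\times\Lambda$, and let $E_k$ be the component of $\widetilde E_k$ containing $a^k$. The spaces $E_k$ form a graded fibrewise group $\cH$ over $G$. Each is equivalent to the identity component of $\cG_k$, and so is nilpotent. Condition (c) holds because $a$ is central. Thus $\cH$ is admissible.

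A based section of $E_k$ consists of a based map $G\to\map_*(M',G)$ together with a based homotopy from its restriction along $\psi$ to $\partial^k$. Such a section exists if and only if $k\langle\alpha,1_G\rangle$ lies in the image of $\psi^*$. So $e(1_G)=N$ and $n_p(\cH)=\nu_p(N)$. The result follows from Proposition~\ref{prop:easy} and Theorem~\ref{thm:abstract}.
\end{proof}

We turn to classifying spaces, for which the answer is completely explicit. Here $G$ need only be connected. If $\beta\in\pi_m(BG)$ classifies a bundle over $S^m$ with gauge group $\cG(\beta)$, then
$$B\cG(\beta)\simeq\map(S^m,BG;\beta)$$
by \cite{Go,AB}. We will use a theorem of Dwyer and Zabrodsky \cite{DZ}. For a homomorphism $\rho\colon P\to G$ from a finite $p$-group, with centralizer $C_G(\rho)$, it says that the natural map
$$BC_G(\rho)\longrightarrow\map(BP,BG;B\rho)$$
induces isomorphisms on fundamental groups and on the mod $p$ homology of universal covers.

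\begin{theorem}\label{thm:BG}
Let $G$ be a compact connected Lie group, and let $\beta\in\pi_m(BG)$ with $m\geq3$. Then $B\cG(k\beta)\peq B\cG(l\beta)$ if and only if $k\beta$ and $l\beta$ generate the same $\Z_{(p)}$-submodule of $\pi_m(BG)_{(p)}$. If $\beta$ has infinite order, then
$$B\cG(k\beta)\simeq B\cG(l\beta)\iff k=\pm l.$$
\end{theorem}

\begin{proof}
Let $\cH$ be the fibrewise group of Example~\ref{ex:map} for $X=S^m$, $Y=BG$ and $f=\beta$. Let $N$ now denote the order of $\beta$, with $N=0$ if it is infinite. The condition on submodules is then (\ref{eq:gcd}). The fibration $E_N$ has a section, given by the constant maps. So $n_p(\cH)\leq\nu_p(N)$. By Proposition~\ref{prop:easy} and Theorem~\ref{thm:abstract}, it remains only to prove the opposite inequality. We may assume that $n=n_p(\cH)$ is finite.

Let $S$ be a maximal torus of $G$. Its elements of $p$-power order are dense in $S$, and $C_G(S)=S$. Descending chains of closed subgroups of $G$ are eventually constant. Hence there is a finite $p$-subgroup $P\subseteq S$ whose centralizer is $S$. Let $\rho\colon P\to G$ be the inclusion.

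By Lemma~\ref{lem:telescope}, $BP$ is a telescope of test complexes $T_r$. The order of each map $T_r\to BG$ is a power of $p$, and is at most $p^n$. So these maps all lift to $E_{p^n}$. The homotopy classes of based lifts over $T_r$ form a finite non-empty set, and the inverse limit of these sets is therefore non-empty. It follows that $B\rho$ itself lifts to $E_{p^n}$. Taking adjoints, we see that $p^n\beta$ lies in the image of the evaluation map
$$\pi_m(\map(BP,BG;B\rho))\longrightarrow\pi_m(BG).$$
By the theorem of Dwyer and Zabrodsky, the $p$-completion of this mapping space is that of $BS$. The latter has no homotopy in degree $m\geq3$. So $p^n\beta$ vanishes in $\pi_m(BG)\otimes\Z_p$, which means that $\nu_p(N)\leq n$.
\end{proof}

Our last example compares the two classifications in a case where the known necessary and sufficient conditions did not agree.

\begin{example}
Let $G=G_2$ and $M=S^4$, and let $\alpha$ generate $\pi_3(G_2)$. Kishimoto, Theriault and Tsutaya \cite{KTT} determined the order $N$ of $\langle\alpha,1_G\rangle$ up to a factor of two: it is $84$ or $168$. They obtained a necessary condition for $\cG_k\simeq\cG_l$ in terms of $84$, and a sufficient condition for local equivalence in terms of $168$. By Theorem~\ref{thm:gauge}, one of these two conditions is the exact local classification, and which one depends only on the order of the Samelson product. In particular, $\cG_{84}$ is $2$-locally equivalent to the gauge group $\cG_0$ of the trivial bundle if and only if $N=84$. There are accordingly either $12$ or $16$ local homotopy types of gauge groups. By Theorem~\ref{thm:BG}, the classifying spaces $B\cG_0,B\cG_1,B\cG_2,\dots$ are nevertheless pairwise inequivalent.
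\end{example}

\end{document}
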